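\documentclass[reqno,12pt,oneside]{amsart}

\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[top=3cm,bottom=2.5cm,left=2.5cm,right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{There are semi-algebraic Denjoy counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A circle homeomorphism without periodic points has no wandering intervals if it is smooth apart from finitely many corners and critical points of power-law type. Does this remain true when exponents smaller than one are also allowed? We show that it does not. We construct Denjoy counterexamples whose graph consists of six line segments and two power arcs, with exponents $d$ and $1/d$, where $d>1$ is as close to one as we please. For rational $d$ these maps are semi-algebraic. They preserve an infinite $\sigma$-finite measure equivalent to Lebesgue measure, and they are return maps of real-analytic vector fields on the torus whose singularities are all hyperbolic.
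\end{abstract}

\maketitle

\section{Introduction}

This paper concerns orientation-preserving circle homeomorphisms that are local diffeomorphisms away from finitely many points, at each of which they follow a power law with some exponent $d>0$. We call such a point a \emph{critical point} if $d>1$, a \emph{corner} if $d=1$, and a \emph{pole} (of the derivative) if $d<1$.

In the absence of poles there is a rich theory. Yoccoz \cite{yoccoz} proved that a multicritical circle map without periodic points is minimal, and so in particular that there is no real-analytic Denjoy counterexample. De Faria and Guarino \cite{dFG} proved that such a map has no $\sigma$-finite invariant measure absolutely continuous with respect to Lebesgue measure. The absence of wandering intervals underlies this result, as it does the whole rigidity theory of these maps.

However, critical points and poles occur together in natural examples. A piecewise algebraic graph may have both horizontal and vertical tangents. The return map of a flow on the torus picks up an exponent greater than one at each saddle of negative divergence, and an exponent less than one at each saddle of positive divergence. Does Denjoy's theorem survive when both are present? Our main result says that it fails, even for extremely simple maps with arbitrarily mild singularities. By a \emph{power arc of order} $d$ we mean the graph of
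\[
x\mapsto c'+A\,(x-c)|x-c|^{d-1}\qquad(A>0)
\]
over a compact interval containing $c$ in its interior.

\begin{maintheorem}\label{mainA}
Let $\rho=[2b_0,1,2b_1,1,2b_2,1,\dots]$, where $(b_m)$ is a bounded sequence of positive integers; for instance, $\rho=(\sqrt3-1)/2$. There exists $d_0>1$ such that, for every $d\in(1,d_0)$, there is a homeomorphism $f$ of $S^1=\R/\Z$ with rotation number $\rho$ and the following properties.
\begin{enumerate}
\item[(i)] The graph of $f$ consists of six line segments, one power arc of order $d$ and one power arc of order $1/d$.
\item[(ii)] There is an open interval $J$ whose iterates $f^k(J)$, $k\in\Z$, are pairwise disjoint. Their union has full Lebesgue measure and contains no singular point of $f$.
\end{enumerate}
\end{maintheorem}

For rational $d$ the graph of $f$ is a semi-algebraic subset of the unit square. Moreover, $f$ is not ergodic with respect to Lebesgue measure, and $\sum_{k\in\Z}f^k_*(\mathrm{Leb}|_J)$ is a $\sigma$-finite invariant measure equivalent to Lebesgue measure. Thus neither the theorem of \cite{yoccoz} nor that of \cite{dFG} extends to general power laws.

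The subject began with Poincar\'e's question \cite{poincare} of whether the Cantor-type behaviour in (ii) can occur for an analytic differential equation on the torus. Denjoy \cite{denjoy} ruled it out for vector fields without zeros. Theorem \ref{mainA} implies that it does occur once hyperbolic zeros are admitted.

\begin{maintheorem}\label{mainB}
There is a real-analytic vector field on the two-dimensional torus, with finitely many zeros, all hyperbolic, that has an analytic closed transversal $\Sigma$ with the following property. The first return map to $\Sigma$ is defined off a finite set, and it extends to a homeomorphism without periodic points that has a wandering interval $J$. Every orbit through $J$ crosses $\Sigma$ infinitely often in both time directions, and its $\alpha$- and $\omega$-limit sets meet $\Sigma$ in the same Cantor set.
\end{maintheorem}

The proof of Theorem \ref{mainA} combines two effects, neither of which can produce a wandering interval alone. The corners are used to arrange that, at every scale, the largest iterates of $J$ near the critical point are \emph{past} iterates. Such an iterate almost touches the critical point, so it is contracted less than its small neighbours on that side. A time-reversal symmetry makes the \emph{future} iterates pass the pole in the same manner. The result is a definite gain at every scale, enough to make the lengths of the iterates summable. Since these lengths in turn determine the distances to the singular points, they are obtained from a fixed point theorem.

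We do not decide whether the corners can be dispensed with, nor whether all exponents and all irrational rotation numbers occur. The vector fields in Theorem \ref{mainB} have saddle connections.

\subsection*{Brief summary}
Section \ref{secprel} reviews earlier work and proves an elementary lemma on Birkhoff sums. In Section \ref{seccrit} we give a combinatorial criterion on the rotation $R_\rho$ that implies the conclusion of Theorem \ref{mainA}. In Section \ref{secproof} we verify the criterion in two steps. Appendix \ref{app} realizes our maps as return maps and proves Theorem \ref{mainB}.

\section{Preliminaries}\label{secprel}

A circle homeomorphism without periodic points is a \emph{Denjoy counterexample} if it has a wandering interval, that is, a non-degenerate interval with pairwise disjoint iterates. We work in the following class.

\begin{definition}\label{defpl}
A \emph{power-law circle map} is an orientation-preserving homeomorphism $f:S^1\to S^1$ that is a local real-analytic diffeomorphism off a finite set $Z$ of \emph{singular points}, and such that for each $z\in Z$ and all small $x\geq0$
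\[
f(z\pm x)=f(z)\pm g_\pm(x)^{d_z}.
\]
Here $d_z>0$ is the \emph{order} of $z$, and $g_\pm$ are real-analytic germs with $g_\pm(0)=0<g_\pm'(0)$.
\end{definition}

If all orders are at least one, such a map is never a Denjoy counterexample. This is due to Denjoy \cite{denjoy} for diffeomorphisms, to Herman \cite{herman} for maps with corners, and to Yoccoz \cite{yoccoz} for maps with critical points.  The cross-ratio estimates in Yoccoz's proof are unaffected by finitely many corners; see \cite{swiatek} and \cite[Chapter IV]{dMvS}. Passing to the inverse, we see that a counterexample made of segments and power arcs needs both a critical point and a pole.

The counterexamples we know of in the literature are of a different nature. Those of Denjoy have a derivative of unbounded variation along the whole orbit of the wandering interval. Those of Hall \cite{hall} and Palmisano \cite{palmisano} have a flat critical point. Affine interval exchange maps may have wandering intervals \cite{levitt,CG,MMY}, but only in genus at least two. As in \cite{denjoy,CG,MMY}, we obtain the wandering interval from Birkhoff sums that tend to infinity in both time directions. Non-negative Birkhoff sums of step functions over rotations with even partial quotients, which appear in Section \ref{secproof}, were studied for a different step function in \cite{ORS,BR}.

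As for flows, Cherry \cite{cherry} found analytic vector fields on the torus with a nowhere dense set of non-trivially recurrent orbits. In his examples the gaps belong to the basin of a node, and the return map is not a homeomorphism. Flows on the torus without saddle connections that contract area near all singularities were analysed in \cite{MSMM}; see \cite{ABZ} for an account of the subject. The saddles in Theorem \ref{mainB} have divergences of both signs.

\subsection{Arithmetic}
Let $\rho=[a_0,a_1,\dots]$ be irrational, with denominators $q_0=1$, $q_1=a_0$ and $q_{n+1}=a_nq_n+q_{n-1}$. Write $\|x\|$ for the distance from $x$ to $\Z$. We use the standard facts \cite{khinchin} that $\|q_n\rho\|<1/q_n$, and that for $n\geq1$
\begin{equation}\label{best}
0<\|k\rho\|\leq\|q_n\rho\|\quad\Longrightarrow\quad|k|\geq q_n .
\end{equation}
From now on $\rho$ has bounded type, so that
\begin{equation}\label{bt}
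\|k\rho\|\geq\frac1{C|k|}\qquad\text{for all }k\neq0 .
\end{equation}

We write $\T=\R/\Z$ for the circle on which the rotation acts, and we \emph{identify the integer $k$ with the point $k\rho\in\T$}. Thus $k\in V$ means $k\rho\in V$, and we may speak of arcs with integer endpoints. By \eqref{bt}, distinct integers in an arc of length $\delta$ differ by at least $1/(C\delta)$.

\subsection{Symmetrized Birkhoff sums}
For $\varphi:\Z\to\R$ define
\[
T\varphi(k)=\sum_{i=0}^{|k|-1}\big(\varphi(i)-\varphi(-1-i)\big).
\]
This function is even, and it is characterized by $T\varphi(0)=0$ and
\begin{equation}\label{cob}
T\varphi(k+1)-T\varphi(k)=\varphi(k)-\varphi(-1-k)\qquad(k\in\Z).
\end{equation}
For an arc $V\subset\T$ we put $G_V=T\one_V$.

\begin{lemma}\label{tower}
Let $V$ be an open arc with distinct integer endpoints $k',k''$, and let $M=\max\{|k'|,|k''|\}$.
\begin{enumerate}
\item[(a)] $|G_V|\leq1+CM|V|$.
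\item[(b)] $G_V$ is constant on any arc containing no integer of absolute value at most $M$.
\item[(c)] $G_V(k)=0$ if $V$ contains no integer of absolute value at most $|k|$.
\item[(d)] Suppose $k',k''<0$ and $|k^0|<\min\{|k'|,|k''|\}$. If $0<\|(k-k^0)\rho\|<1/(CM)$, then $G_V(k)=G_V(k^0)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=-1-k'-k''$. The mirror image $-\rho-V$ of $V$ is the translate $V+n\rho$. So the right-hand side of \eqref{cob} is $\one_V(k)-\one_V(k-n)$, and $G_V=F-F(0)$, where
\[
F=\sum_{i=1}^{n}\one_{V+i\rho}\quad\text{if }n\geq0,\qquad\qquad F=-\sum_{i=0}^{-n-1}\one_{V-i\rho}\quad\text{if }n<0 .
\]
Each sum has at most $2M+1$ terms, so (a) follows from \eqref{bt}. All endpoints of the arcs involved are integers of absolute value at most $M$, which gives (b). Part (c) is immediate from the definition of $T$.

In case (d) we have $n>0$. The endpoints of the arcs on one side are $k'+1,\dots,-1-k''$, and those on the other side are $k''+1,\dots,-1-k'$. Hence $k^0$ is the left endpoint of exactly one of the arcs and the right endpoint of exactly one. By \eqref{bt}, no other endpoint lies within $1/(CM)$ of $k^0$. So $k$ belongs to all the arcs containing $k^0$, and to exactly one more.
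\end{proof}

\section{A criterion for the existence of wandering intervals}\label{seccrit}

Suppose we are given the following data:
\begin{itemize}
\item integers $1=N_0<N_1<\cdots$ with bounded ratios $N_{j+1}/N_j$, which define the \emph{level} $h(k)=\min\{j\geq0:|k|\leq N_j\}$ of an integer $k$;
\item an even function $s:\Z\to\Z$;
\item open arcs $U_j$ with integer endpoints, with $U_0=\T\setminus\{0\}$ and $\overline{U_{j+1}}\subset U_j$.
\end{itemize}
Throughout this section, $C$ denotes constants greater than one that depend only on $\rho$ and these data. Their values may change from line to line.

\medskip
\noindent{\sl Standing Hypothesis.} The following hold for all $j\geq0$.
\begin{enumerate}
\item[(i)] There are four points in $\T\setminus\Z\rho$ such that $s(k+1)-s(k)$ is constant on each complementary arc. The arcs $\overline{U_1}$ and $-\rho-\overline{U_1}$ are disjoint from each other and from these points.
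\item[(ii)] We have $s=j$ at the endpoints of $U_j$, and $s>j$ in $U_j$.
\item[(iii)] We have $|U_j|\leq C/N_j$, and every integer in $\overline{U_j}$ has level at least $j$. One endpoint $k_j$ of $U_j$ has level $j$, and the other has level at most $j+1$.
\item[(iv)] The function $E=\sum_{i\geq1}G_{U_i}$ satisfies, for all $k\in\overline{U_j}$,
\[
E(k)-E(k_j)\geq h(k)-j-C\big(s(k)-j+1\big).
\]
\end{enumerate}
\medskip
By (iii) and Lemma \ref{tower}(c), the sum defining $E(k)$ is finite. Note that $k_0=0$.

\begin{theorem}\label{crit}
Under the standing hypothesis, the conclusion of Theorem \ref{mainA} holds for the rotation number $\rho$.
\end{theorem}

We first record some consequences of (iii). By \eqref{bt},
\begin{equation}\label{count}
\#\{k\in\overline{U_j}:h(k)\leq j+n\}\leq C^{n+1}.
\end{equation}
Next, let $i\geq1$ and let $V\subset U_i$ be an open arc whose endpoints are integers of level at most $i+n$. For $k\in\overline{U_j}$, Lemma \ref{tower} gives
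\begin{equation}\label{local}
|G_V|\leq C^{n+1},\qquad\text{and}\qquad G_V(k)=G_V(k_j)\ \text{ unless }\ j-n\leq i\leq h(k).
\end{equation}
Indeed, if $i+n<j$ we apply part (b) to $\overline{U_j}$. If $i>h(k)\geq j$, both values vanish by part (c). Taking $V=U_i$ and $n=1$, we obtain
\begin{equation}\label{Eup}
|E(k)-E(k_j)|\leq\sum_{i\geq1}|G_{U_i}(k)-G_{U_i}(k_j)|\leq C\big(h(k)-j+1\big)\qquad(k\in\overline{U_j}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{crit}]
Let $\kappa=d-1\in(0,1)$ be small, let $w$ be large, and put $W=w/\kappa$. No constant below depends on $\kappa$ or $w$.

\medskip
\noindent\emph{Step 1: a compact family of length sequences.}
Let $\mathcal K$ be the set of even functions $e:\Z\to\R$ with $e(0)=0$ and
\begin{equation}\label{defK}
|e(k)-e(k_j)|\leq\tfrac12\big(h(k)-j+1\big)\qquad\text{for all }j\geq0\text{ and all }k\in\overline{U_j}.
\end{equation}
This set is non-empty and convex. By the case $j=0$, it is compact in the product topology. For $e\in\mathcal K$ define
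\[
\lambda=Ws+w(E+e),\qquad\ell_k=\exp(-\lambda(k)),\qquad t_j=\lambda(k_j).
\]
By (ii), (iii), \eqref{Eup} and \eqref{defK},
\begin{equation}\label{ends}
|t_{j+1}-t_j-W|\leq Cw,\qquad\text{and}\qquad|\lambda-t_j|\leq Cw\ \text{ at both endpoints of }U_j .
\end{equation}
By (iv) and \eqref{defK}, for $k\in\overline{U_j}$ we have
\[
\lambda(k)-t_j\geq(W-Cw)\big(s(k)-j\big)+\tfrac w2\big(h(k)-j\big)-Cw .
\]
Since $\kappa$ is small, $W>Cw$. For $k\in U_j$ we have $s(k)\geq j+1$, and therefore
\begin{equation}\label{decay}
\ell_k\leq\exp\big(-t_{j+1}+Cw-wn/2\big)\qquad\text{if }k\in U_j\text{ and }h(k)=j+n .
\end{equation}
For large $w$, the case $j=0$ of \eqref{count} and \eqref{decay} shows that the $\ell_k$ are dominated by a summable sequence independent of $e$.

Following Denjoy, on a circle of length $L=\sum_k\ell_k$ we place disjoint open intervals $J_k$ of length $\ell_k$, called \emph{gaps}, in the cyclic order of the points $k\rho$. We centre $J_0$ at the origin, so that $J_{-k}=-J_k$. The complement of the gaps is a Cantor set $K$ of measure zero.

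For $j\geq1$, let $\widehat U_j$ be the closure of $\bigcup_{k\in U_j}J_k$. This is a closed interval. It is flanked by the two gaps indexed by the endpoints of $U_j$, which we call its \emph{end gaps}. By \eqref{count}, \eqref{ends} and \eqref{decay}, there is a constant $B$ such that
\begin{equation}\label{geom}
\begin{gathered}
|\widehat U_j|<\exp(-t_{j+1}+Bw),\qquad|t_{j+1}-t_j-W|\leq Bw,\\
\text{both end gaps of $\widehat U_j$ are longer than }\exp(-t_j-Bw).
\end{gathered}
\end{equation}
We take $\kappa$ so small that $W>3Bw$. The intervals $\widehat U_j$ shrink to a point $c\in K$, which will be the critical point.

\medskip
\noindent\emph{Step 2: the operator.}
Let $P(x)=x|x|^{\kappa}$. For $k\in U_1$, let $r_k$ be the distance, measured in $\widehat U_1$, from $c$ to the farther endpoint of $J_k$. Define $\beta(k)$ by
\[
|P(J_k-c)|=d\,r_k^{\kappa}\,\ell_k\exp(-\beta(k)).
\]
Then $\exp(-\beta(k))$ is the mean of $(1-y)^\kappa$ over $0\leq y\leq\ell_k/r_k$. It lies between $1-\ell_k/(2r_k)$ and $1$, so
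\begin{equation}\label{beta}
0\leq\beta(k)\leq\ell_k/r_k\leq1 .
\end{equation}
Put
\[
\varphi(k)=\kappa\,(-\log r_k-t_1)+\beta(k)\qquad(k\in U_1),
\]
and let $\varphi(k)=\beta(k)=0$ for $k\notin U_1$. Thus
\begin{equation}\label{image}
\ell_k\exp(-\varphi(k))=d^{-1}\exp(\kappa t_1)\,|P(J_k-c)|\qquad(k\in U_1).
\end{equation}
Finally, define
\[
\Phi(e)=w^{-1}T\varphi-E .
\]
This is an even function that vanishes at $0$. Each $r_k$ is the sum of the $\ell_i$ over a set of indices that does not depend on $e$. By dominated convergence, $\Phi$ is continuous on $\mathcal K$.

\medskip
\noindent\emph{Step 3: $\Phi$ maps $\mathcal K$ into itself.}
For $t\geq t_1$, let $V_t=\{k\in U_1:r_k<\exp(-t)\}$. By \eqref{geom} we have $r_k<\exp(-t_1)$ on $U_1$, so
\[
\varphi=\kappa\int_{t_1}^\infty\one_{V_t}\,dt+\beta .
\]
Since $K$ is a null set, for almost every $t$ each of the two points $c\pm\exp(-t)$ lies either in a gap or beyond $\widehat U_1$. Then $V_t$ is the set of integers in an open arc with integer endpoints. On each side, the endpoint is the index of that gap, or else the endpoint of $U_1$.

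By \eqref{geom}, $V_t\supset U_i$ when $t\leq t_{i+1}-Bw$, and $V_t\subset U_i$ when $t\geq t_i+Bw$. Also $V_t\subset U_1$ for all $t$. Put $\Delta_i=[t_{i+1}-Bw,\,t_{i+1}+Bw]$. Then
\[
\int_{t_1}^\infty\one_{V_t}\,dt=\sum_{i\geq1}(W+\delta_i)\one_{U_i}+\sum_{i\geq1}\int_{\Delta_i}\one_{V_t}\,dt,\qquad|\delta_i|\leq3Bw,
\]
and $V_t\subset U_i$ for $t\in\Delta_i$. Apply $T$ and use $\kappa W=w$. The main term cancels against $E$, leaving
\begin{equation}\label{three}
w\,\Phi(e)=\kappa\sum_{i\geq1}\delta_i\,G_{U_i}+\kappa\sum_{i\geq1}\int_{\Delta_i}G_{V_t}\,dt+T\beta .
\end{equation}
Fix $k\in\overline{U_j}$ and write $H=h(k)-j+1$. We bound the difference between the values at $k$ and at $k_j$ of each term in \eqref{three}. We will use the numbers
\[
\varepsilon_n=\min\{1,\exp(C_1w-wn/2)\},
\]
where $C_1$ is a sufficiently large constant. Since $\varepsilon_n\leq\exp(-wn/4)$ for $n\geq4C_1$, for any fixed $C$ the series
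\begin{equation}\label{series}
\sum_{n\geq0}(n+1)\,C^{n+1}\varepsilon_n
\end{equation}
remains bounded as $w\to\infty$.

\smallskip
\emph{The first term} contributes at most $C\kappa wH$, by \eqref{Eup}.

\smallskip
\emph{The second term.} Let $\Delta_{i,n}$ be the set of $t\in\Delta_i$ for which the larger of the levels of the endpoints of $V_t$ is $i+n$. By (iii), the sets $\Delta_{i,n}$ with $n\geq0$ cover $\Delta_i$ up to a null set. If $n\geq2$ and $t\in\Delta_{i,n}$, then one of the points $c\pm\exp(-t)$ lies in a gap $J_m$ with $m\in U_i$ and $h(m)=i+n$. For a given $m$, the set of such $t\in\Delta_i$ has measure at most $\ell_m\exp(t_{i+1}+Bw)$. Combining \eqref{count} and \eqref{decay} with $|\Delta_i|=2Bw$, we get
\[
|\Delta_{i,n}|\leq w\,C^{n+1}\varepsilon_n\qquad\text{for all }n\geq0 .
\]
By \eqref{local}, for each $n$ at most $H+n\leq(n+1)H$ values of $i$ contribute. For each of them, the integrand differs between $k$ and $k_j$ by at most $2C^{n+1}$. By \eqref{series}, the second term contributes at most $C\kappa wH$.

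\smallskip
\emph{The third term.} The difference $T\beta(k)-T\beta(k_j)$ involves only integers whose absolute value lies between $|k|$ and $|k_j|$, each at most once. Their levels lie in $[j,h(k)]$. Consider an integer $m\in U_1$ of a given level $p$. By (iii), $m\in U_i\setminus U_{i+1}$ for some $i=p-n$ with $n\geq0$. Then $r_m$ is at least the length of an end gap of $\widehat U_{i+1}$, so $\beta(m)\leq\varepsilon_n$ by \eqref{decay}, \eqref{geom} and \eqref{beta}. For each $n$ there are at most $C^{n+1}$ such integers $m$. By \eqref{series}, $\sum_{h(m)=p}\beta(m)\leq C$. So the third term contributes at most $CH$.

\smallskip
Altogether,
\[
|\Phi(e)(k)-\Phi(e)(k_j)|\leq C\,(\kappa+w^{-1})\,H .
\]
We now fix $w$ large. For all sufficiently small $\kappa$ the right-hand side is at most $H/2$, and so $\Phi(\mathcal K)\subset\mathcal K$.

\medskip
\noindent\emph{Step 4: the map.}
By the Schauder--Tychonoff theorem, $\Phi$ has a fixed point in $\mathcal K$. For this point $\lambda=Ws+T\varphi$. Writing $\chi(k)=s(k+1)-s(k)$ and using \eqref{cob}, we get
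\begin{equation}\label{ratio}
\ell_{k+1}=\ell_k\exp\big(-W\chi(k)-\varphi(k)+\varphi(-1-k)\big).
\end{equation}
Since the gaps are ordered as the orbit of the rotation, there are orientation-preserving homeomorphisms $f$ with $f(J_k)=J_{k+1}$ for all $k$. They all agree on $K$, they have rotation number $\rho$, and they may be chosen freely on each gap.

We make the choice using the following observation. Let $I$ be an interval with endpoints in $K$. Let $g$ be an increasing, absolutely continuous function on $I$ such that $|g(J_k)|=\ell_{k+1}$ whenever $J_k\subset I$. Since $K$ is a null set, $g$ and $f$ have the same increments between points of $K\cap I$. So we may take $f$ equal to $g$ plus a constant on $I$.

For $k\in U_1$, hypothesis (i) shows that $\chi(k)$ is constant and that $\varphi(-1-k)=0$. By \eqref{image} and \eqref{ratio}, $\ell_{k+1}=A\,|P(J_k-c)|$ for some constant $A>0$. Hence we may take
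\[
f(x)=f(c)+A\,P(x-c)\qquad(x\in\widehat U_1),
\]
which is a power arc of order $d$.

The interval $\widehat U^*=-f(\widehat U_1)$ contains exactly the gaps $J_{-1-k}$ with $k\in U_1$, and it is disjoint from $\widehat U_1$. On it we take $f(x)=-f^{-1}(-x)$. This sends $J_{-1-k}$ onto $J_{-k}$, as required, and it is a power arc of order $1/d$.

The four points in (i) correspond to four points of $K$, which cut the complement of $\widehat U_1\cup\widehat U^*$ into six intervals. On each of these the ratio $\ell_{k+1}/\ell_k=\exp(-W\chi(k))$ is constant, so we may take $f$ affine there.

All the singular points of $f$ lie in $K$. Rescaling the circle to unit length and putting $J=J_0$, we obtain the conclusion of Theorem \ref{mainA}.
\end{proof}

\begin{remark}
The four corners at the ends of the two power arcs are endpoints of gaps. They can be removed by changing $f$ inside those gaps. The resulting counterexample is a $C^\infty$ local diffeomorphism off six points: four corners, one critical point and one pole.
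\end{remark}

\section{Proof of Theorem \ref{mainA}}\label{secproof}

It remains to verify the standing hypothesis for $\rho=[2b_0,1,2b_1,1,\dots]$. In this section the constants $C$ depend only on $\sup b_m$.

Put $Q_m=q_{2m}$ and $x_m=\|Q_m\rho\|$. Put also $y_0=1$ and $y_m=\|q_{2m-1}\rho\|$ for $m\geq1$. Then $x_0=\rho<1/2$ and $x_m\equiv Q_m\rho\pmod1$. The Euclidean algorithm reads
\begin{equation}\label{euclid}
y_m=2b_mx_m+y_{m+1},\qquad x_m=y_{m+1}+x_{m+1}.
\end{equation}
We also have
\begin{equation}\label{growth}
3Q_m\leq Q_{m+1}\leq CQ_m,\qquad x_{m+1}<x_m/3,\qquad x_m<1/Q_m .
\end{equation}

\subsection{First step}
We construct the function $s$. A \emph{tile} is an interval oriented from one endpoint, its \emph{foot}, to the other, its \emph{head}. A tile of type $X_m$ has length $x_m$ and \emph{rise} $1$. A tile of type $Y_m$ has length $y_m$ and rise $2$.

We write a row of tiles as a word, from left to right, with a bar over the tiles that point to the left. For a word $\omega$ we write $\bar\omega$ for its mirror image, obtained by reversing both the order and the orientations. By \eqref{euclid}, tiles can be subdivided according to the rules
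\begin{equation}\label{rules}
Y_m\;\longrightarrow\;X_m^{\,b_m}\;Y_{m+1}\;\bar X_m^{\,b_m},\qquad\qquad X_m\;\longrightarrow\;Y_{m+1}\;\bar X_{m+1},
\end{equation}
and their mirror images.

Start with $[0,1]$ as a tile $Y_0$ with foot $0$, and subdivide indefinitely. The endpoints of all the tiles obtained are called \emph{vertices}. The rules preserve the total signed rise, since $b_m+2-b_m=2$ and $2-1=1$. Hence there is a unique integer-valued function $\sigma$ on the vertices such that $\sigma(0)=0$ and $\sigma$ increases by the rise from the foot to the head of every tile.

\begin{lemma}\label{paths}
Let $v$ be a vertex in a tile with foot $u$. Then $\sigma(v)\geq\sigma(u)$, with equality only if $v=u$. Modulo $1$, the difference $v-u$ is a sum of at most $\sigma(v)-\sigma(u)$ terms of the form $\pm x_i$. If $\sigma(v)=\sigma(u)+1$, then $|v-u|=x_i$ for some $i$.
\end{lemma}

\begin{proof}
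Call a \emph{path} a sequence of tiles in which the head of each is the foot of the next. In both rules \eqref{rules}, the foot of every new tile is reached from the foot of the old tile by a (possibly empty) path. For the barred tiles, this path begins with the old tile itself. By induction on the number of subdivisions, $v$ is reached from $u$ by a path.

Along a path, a tile $X_i$ raises $\sigma$ by $1$ and moves us by $\pm x_i$. A tile $Y_i$ raises $\sigma$ by $2$ and moves us by $\pm(x_{i-1}-x_i)$, or by $1$ if $i=0$. All the claims follow.
\end{proof}

\begin{lemma}\label{mirror}
Let $I$ be a tile pointing to the right, or the interval $[\rho,1]$. The reflection $v\mapsto v^*$ of $I$ in its midpoint preserves the set of vertices in $I$, and the midpoint is not a vertex. For every vertex $v$ in the left half of $I$, the difference $\sigma(v^*)-\sigma(v)$ equals the rise of $I$, where $[\rho,1]$ is given rise $1$.
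\end{lemma}

\begin{proof}
The mirror image of the second rule is $\bar X_m\to X_{m+1}\bar Y_{m+1}$. Using it, we obtain
\[
\begin{aligned}
Y_m&=\omega\,Y_{m+1}\,\bar\omega&&\text{with }\omega=X_m^{\,b_m},\\
X_m&=\omega\,X_{m+2}\,\bar\omega&&\text{with }\omega=X_{m+1}^{\,b_{m+1}}\,Y_{m+2},\\
[\rho,1]&=\omega\,X_1\,\bar\omega&&\text{with }\omega=X_0^{\,b_0-1}\,Y_1 .
\end{aligned}
\]
In each case the reflection exchanges $\omega$ and $\bar\omega$, together with all their subdivisions. So $\sigma(v^*)-\sigma(v)$ is constant on the vertices of $\omega$, and it equals the rise of the central tile.

The central tile points to the right and has the same rise and the same midpoint as $I$, so we may repeat the argument inside it. The successive central tiles shrink to the midpoint, which is interior to all of them and hence is not a vertex.
\end{proof}

Modulo $1$, the set of vertices is contained in $\Z\rho$. By Lemma \ref{mirror} for $[0,1]$, it is invariant under $v\mapsto-v$. By the same lemma for $[0,\rho]$ and $[\rho,1]$, it is invariant under $v\mapsto\rho-v$. It is therefore invariant under the rotation, so it is all of $\Z\rho$. We define
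\[
s(k)=\sigma(\|k\rho\|),
\]
which is an even function of $k$.

\begin{lemma}\label{step}
We have $s(k+1)-s(k)=1$ if $k\rho$ lies in $\big(-\frac\rho2,\frac12-\rho\big)\cup\big(\frac{1-\rho}2,\frac12\big)$ modulo $1$, and $s(k+1)-s(k)=-1$ otherwise.
\end{lemma}

\begin{proof}
Regard $s$ as a function of the vertex $v\in[0,1]$. By Lemma \ref{mirror}, $s=\sigma$ on $[0,\frac12)$ and $s=\sigma-2$ on $(\frac12,1]$. For $v\equiv-k\rho$ we have $s(k+1)-s(k)=s(\rho-v)-s(v)$.

Apply Lemma \ref{mirror} to $[0,\rho]$ and to $[\rho,1]$. On the six intervals into which $[0,1]$ is cut by the points
\[
\tfrac\rho2<\rho<\tfrac12<\tfrac{1+\rho}2<\tfrac12+\rho ,
\]
the difference $s(\rho-v)-s(v)$ takes the values $1,-1,-1,1,-1,1$, in this order. Replacing $v$ by $-v$ gives the statement.
\end{proof}

\subsection{Second step}
We construct the arcs $U_j$. Let $N_j=Q_{2j}$ and $u_0=0$, and for $j\geq1$ put
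\[
u_j=u_{j-1}+x_{2j},\qquad v_j=u_{j-1}+x_{2j-1},\qquad U_j=(-v_j,-u_j).
\]
Since $x_{2j+1}<x_{2j-1}-x_{2j}$, we have $\overline{U_{j+1}}\subset U_j$. The endpoints of $U_j$ are the integers $-m_j$ and $k_j=-n_j$, where $m_0=0$ and
\[
m_j=Q_2+Q_4+\dots+Q_{2j},\qquad n_j=m_{j-1}+Q_{2j-1}.
\]
The essential point is that \emph{both endpoints are negative integers}.

By \eqref{rules}, a right-pointing tile $Y_m$ with foot $u$ contains right-pointing tiles $X_i$ and $Y_i$ with foot $u$ for all $i\geq m$. Moreover, $u+x_m$ is the foot of a right-pointing tile $Y_{m+1}$. By induction, $u_{j-1}$ is the foot of right-pointing tiles $X_{2j-1}$ and $X_{2j}$, whose heads are $v_j$ and $u_j$ respectively.

\begin{prop}\label{verify}
The data $N_j$, $s$ and $U_j$ satisfy the standing hypothesis.
\end{prop}

\begin{proof}
(i) The first assertion is Lemma \ref{step}. The four points are $-\frac\rho2$, $\frac12-\rho$, $\frac{1-\rho}2$ and $\frac12$, and they are not in $\Z\rho$ because $\rho$ is irrational. The second assertion holds because $\overline{U_1}\subset(-\frac\rho3,0)$ and $-\rho-\overline{U_1}\subset(-\rho,-\frac{2\rho}3)$.

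\smallskip
(ii) For $j=0$ this follows from Lemma \ref{paths}. For $j\geq1$ we have $\sigma(u_j)=\sigma(v_j)=j$ by induction. Apply Lemma \ref{paths} to the tile $[u_{j-1},v_j]$. The only vertices in it with $\sigma\leq j$ are $u_{j-1}$ and points $u_{j-1}+x_i$. None of these lies strictly between $u_j$ and $v_j$.

\smallskip
(iii) The case $j=0$ is trivial, so let $j\geq1$. By \eqref{growth} we have $|U_j|<x_{2j-1}\leq C/N_j$ and $m_{j-1}\leq\frac98Q_{2j-2}\leq\frac38Q_{2j-1}$. If $k\in\overline{U_j}$, then $0<\|(k+m_{j-1})\rho\|\leq x_{2j-1}$. So $|k+m_{j-1}|\geq Q_{2j-1}$ by \eqref{best}. Hence $|k|\geq\frac58Q_{2j-1}>N_{j-1}$, that is, $h(k)\geq j$. Finally, $n_j\leq\frac{11}8Q_{2j-1}\leq N_j$ and $m_j\leq N_{j+1}$.

\smallskip
(iv) Let $k\in\overline{U_j}$. Apply Lemma \ref{paths} to the tile $[u_{j-1},v_j]$, or to $[0,1]$ if $j=0$. Since $\rho$ is irrational, we obtain an identity between integers
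\begin{equation}\label{digits}
k=-m_{j-1}+\sum_{l=1}^{\nu}\pm Q_{p_l},\qquad\nu\leq s(k)-j+1,
\end{equation}
where $m_{-1}=0$. For $i>j$ put
\[
\gamma_i=9^{\,j-i}+\sum_{l=1}^{\nu}3^{-|p_l-2i|}.
\]
Write $k=k^0+k^1$, where $k^1$ collects the terms of \eqref{digits} with $p_l>2i$. By \eqref{growth},
\[
|k^0|\leq\gamma_iN_i,\qquad\|k^1\rho\|\leq\gamma_i/N_i .
\]
Suppose that $j<i\leq h(k)$ and that $\gamma_i$ is smaller than a suitable positive constant. Then $h(k^0)<i$, so $k^1\neq0$, and $G_{U_i}(k^0)=0$ by Lemma \ref{tower}(c). Both endpoints of $U_i$ are negative, and their absolute values lie between $N_{i-1}+1$ and $2N_i$. So Lemma \ref{tower}(d) applies and gives $G_{U_i}(k)=1$. On the other hand, $G_{U_i}(k_j)=0$, because $h(k_j)<i$.

Since $\sum_{i>j}\gamma_i\leq C(\nu+1)$, it follows that $G_{U_i}(k)-G_{U_i}(k_j)=1$ for all but at most $C(\nu+1)$ of the indices $i$ with $j<i\leq h(k)$. By \eqref{local}, which uses only (iii), this difference is always bounded by $C$, and it vanishes unless $j-1\leq i\leq h(k)$. Summing over $i$, we get
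\[
E(k)-E(k_j)\geq h(k)-j-C(\nu+1),
\]
and (iv) follows from the bound on $\nu$.
\end{proof}

\subsection{The punchline}
Proposition \ref{verify} and Theorem \ref{crit} together prove Theorem \ref{mainA}.

\appendix

\section{Power-law circle maps as return maps\\ of analytic flows}\label{app}

We use two classical facts, which follow from the work of Cartan \cite{cartan} and Grauert \cite{grauert}. First, on a second countable real-analytic manifold, the first cohomology group of the sheaf of real-analytic functions vanishes. Second, compact real-analytic manifolds that are diffeomorphic are analytically diffeomorphic.

We also use the usual gluing of analytic vector fields. If an exit transversal is identified with an entry transversal by an analytic diffeomorphism, then flow box coordinates define an analytic structure across the seam, and the glued vector field is analytic for it.

\begin{prop}\label{realize}
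Let $f$ be a power-law circle map with singular set $Z\neq\emptyset$. There is a real-analytic vector field on the torus, with $4\,\#Z$ zeros, all hyperbolic, that has a closed transversal analytically identified with $S^1$ on which the first return map is $f|_{S^1\setminus Z}$.
\end{prop}

\begin{proof}
For $\gamma>0$, consider the linear saddle $\dot\xi=\xi$, $\dot\eta=-\gamma\eta$ on the square $[-1,1]^2$. The orbit that enters at $(\xi,\pm1)$, with $\xi\neq0$, leaves at $(\operatorname{sgn}\xi,\pm|\xi|^\gamma)$.

Fix $z\in Z$, and let $d_z$ and $g_\pm$ be as in Definition \ref{defpl}. Take two such squares, $A$ with $\gamma=1$ and $B$ with $\gamma=d_z$. For each sign and all small $|\eta|$, glue the point $(\pm1,\eta)$ of $A$ to the point $(g_\pm(\eta),\pm1)$ of $B$. Both gluings respect the standard orientations of the squares. For a small $\epsilon>0$, let $\Pi_z$ be the union of all the separatrices and of the orbits entering $A$ at the points $(\xi,\pm1)$ with $|\xi|<\epsilon$.

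The surface $\Pi_z$ is a ribbon around a loop formed by two saddle connections, with two tails pointing outwards and two pointing inwards. Removing the separatrices leaves four bands of orbits.
\begin{itemize}
\item In the two \emph{outer} bands, the orbit entering $A$ at $(\pm x,1)$, with $0<x<\epsilon$, leaves $B$ at the point
\[
\big(1,\pm g_\pm(x)^{d_z}\big)=\big(1,\,f(z\pm x)-f(z)\big).
\]
\item In the two \emph{inner} bands, orbits enter $A$ through the side $\eta=-1$ and leave $B$ through the side $\xi=-1$.
\end{itemize}
Each band has analytic coordinates $(x,\tau)\in(0,\epsilon)\times[0,1]$. Here $x$ is the value of $|\xi|$ at entry, and $\tau$ is the elapsed time divided by the total transit time.

We now attach strips, each carrying the vector field $\partial/\partial\tau$. For every component $I$ of $S^1\setminus Z$, take the strip $I\times[0,1]$. Identify its two ends with the corresponding outer bands by $(x,\tau)\mapsto(z\pm x,\tau)$. For every $z\in Z$, take the strip $(0,3\epsilon)\times[0,1]$. Identify its two ends with the two inner bands of $\Pi_z$ by $(x,\tau)\mapsto(x,\tau)$ and $(x,\tau)\mapsto(3\epsilon-x,\tau)$. This turns the inner side of the loop in $\Pi_z$ into a disc with two holes.

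The result is a compact analytic surface $M$, an annulus with $2\,\#Z$ holes. The entry circle of the annulus is analytically identified with $S^1$ by the first coordinate of the strips $I\times[0,1]$. The exit circle is analytically identified with $S^1$ by $(x,1)\mapsto f(x)$ on these strips, and by $(1,\eta)\mapsto f(z)+\eta$ on the squares $B$. The displayed formula shows that the two expressions agree where both are defined.

On overlaps, the vector fields of the pieces differ by positive analytic factors. The pieces and their gluing maps extend slightly across $\partial M$. So the logarithms of these factors form an analytic cocycle on an open surface containing $M$, and this cocycle is a coboundary. After multiplying the local vector fields by positive analytic functions, we therefore obtain a single analytic vector field on $M$. It is transverse to $\partial M$, and its zeros are still hyperbolic saddles.

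Glue the exit circle of the annulus to the entry circle by the identity of $S^1$. Each hole is bounded by an analytic circle, along which the field points either into $M$ or out of $M$. Cap it with a disc carrying a linear source or a linear sink, respectively. We obtain a closed analytic surface that is diffeomorphic to the torus, and hence analytically diffeomorphic to it. By construction, the first return map to the glued circle is $f|_{S^1\setminus Z}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
The map $f$ of Theorem \ref{mainA} is a power-law circle map, so Proposition \ref{realize} applies to it. The iterates of $J$ avoid $Z$. Hence every orbit through $J$ crosses the transversal exactly once in each interval $f^k(J)$, $k\in\Z$. In both time directions, these crossings accumulate precisely on the minimal Cantor set of $f$.
\end{proof}

\end{document}
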